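\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}

\title{Non-Preemptive Scheduling on Interval Graphs:\\ An Approximation Scheme for Dynamic Storage Allocation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study non-preemptive scheduling of jobs whose conflicts form an interval graph. For the makespan objective, this is the classical dynamic storage allocation problem. Its best known approximation ratio has been $2+\eps$ since the work of Buchsbaum, Karloff, Kenyon, Reingold, and Thorup (STOC 2003).

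Our main result is a deterministic $(1+\eps)$-approximation that runs in time $f(\eps)$ times a fixed polynomial in the input size. Since the problem is strongly NP-hard, this determines its approximability. The algorithm also handles delivery times, and it yields an approximation scheme for the total weighted completion time of any fixed number of groups. At its core is a method that packs the small jobs into larger ones, without knowledge of an optimal schedule, while changing the optimum only slightly.
\end{abstract}

\section{Introduction}

We give an approximation scheme for non-preemptive makespan minimization on interval graphs. Makespan problems of this kind are the bottleneck in the work of Lindermayr, Liu, and Megow~\cite{LLM25} on polytope scheduling with groups. They obtain essentially optimal guarantees for preemptive problems. Their non-preemptive results, in contrast, rest on a makespan subroutine for each environment. For interval graphs, that subroutine addresses a problem with a long history under several names.
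\begin{itemize}
\item \textbf{Dynamic Storage Allocation:} Objects with known sizes and lifetimes must each receive a contiguous block of memory, from which they never move. The goal is to use as little memory as possible~\cite[problem SR2]{GJ79}.
\item \textbf{Non-Preemptive Multicoloring:} Each vertex $j$ of an interval graph must receive $p_j$ consecutive colors, and adjacent vertices must receive disjoint sets. The goal is to use as few colors as possible.
\item \textbf{Scheduling on a Line:} Each job simultaneously occupies a given interval of machines, or of links of a path, for $p_j$ time units. The goal is to minimize the makespan.
\end{itemize}

We use the following formulation. There are $n$ jobs. Job $j$ has a \emph{size} $p_j>0$, a \emph{tail} (or delivery time) $q_j\ge0$, and a \emph{span} $I_j$, which is a non-empty interval of integer \emph{positions}. Without loss of generality, $I_j\subseteq\{1,\dots,2n\}$. A \emph{schedule} chooses start times $y_j\ge0$ such that the rectangles $I_j\times[y_j,y_j+p_j)$ are pairwise disjoint. Job $j$ completes at $C_j:=y_j+p_j$. The \emph{value} of a schedule is $\max_j(C_j+q_j)$, and $\opt$ denotes the smallest possible value. Dynamic storage allocation is the case in which all tails are zero.

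In non-preemptive sum multicoloring with groups (npSMC-G)~\cite{LLM25}, we are instead given a family $\mathcal S$ of job sets with weights $w_S>0$, and we minimize $\sum_{S\in\mathcal S}w_S\max_{j\in S}C_j$. For integer sizes, start times can be rounded down to integers, so schedules and colorings are interchangeable.

\subsection{Our Results}

\begin{table}[tb]
\caption{Approximation ratios for non-preemptive scheduling on interval graphs.}\label{tab:results}
\centering
\begin{tabular}{lrr}
\toprule
problem & known bound & new bound\\
\midrule
dynamic storage allocation & $2+\eps$~\cite{BKKRT04} & $1+\eps$\\
makespan with delivery times & -- & $1+\eps$\\
npSMC-G, fixed number of groups & $10.874$~\cite{LLM25} & $1+\eps$\\
\bottomrule
\end{tabular}
\end{table}

Table~\ref{tab:results} compares our results with the best bounds known to us.

\medskip\noindent\textbf{Makespan.}
Our main theorem is an efficient polynomial-time approximation scheme.

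\begin{theorem}\label{thm:main}
There are a computable function $f$ and a deterministic algorithm that, given an instance and $\eps>0$, computes a schedule of value at most $(1+\eps)\opt$. Its running time is $f(\eps)$ times a fixed polynomial in the input size.
\end{theorem}

\begin{corollary}
Dynamic storage allocation admits a polynomial-time $(1+\eps)$-approximation for every $\eps>0$.
\end{corollary}

Dynamic storage allocation is strongly NP-hard~\cite{GJ79}, so there is no fully polynomial scheme unless $\mathrm P=\mathrm{NP}$. Our function $f$ grows extremely fast, and we do not try to optimize it.

Instances with only large jobs can be handled by dynamic programming, and instances with only small jobs by a theorem of Buchsbaum et al.~\cite{BKKRT04}. Scheduling the two kinds one after the other gives the ratio $2+\eps$. The usual way to combine them more tightly is to find a range of medium sizes that contributes little and to set it aside. This fails here, because every range of sizes may fill the entire schedule at some position. Choosing the range locally is also problematic, because a small job with a long span passes through many positions that require different choices.

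We overcome this with two ideas. The first concerns a bounded set of positions in an arbitrary schedule. We show that the small jobs through these positions can be enclosed in boxes while almost all other jobs stay in place (Section~\ref{sec:boxing}). Consequently, we can replace these small jobs by larger jobs, called \emph{slabs}, at an arbitrarily small cost (Section~\ref{sec:slabs}). This works at many positions simultaneously, provided that no small job contains too many of them.

The second idea removes the small jobs whose spans are too long (Section~\ref{sec:scheme}). We add a small reserve of empty slabs and move a batch of such jobs into it. We then use the first idea to turn the space that the batch has vacated into new empty slabs. The reserve is thus restored and can be reused, so we pay for it only once. After a constant number of stages, no small job is left.

\medskip\noindent\textbf{Group Completion Times.}
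Tails allow us to encode deadlines, which gives the following result.

\begin{theorem}\label{thm:groups}
For every fixed number of groups and every $\eps>0$, there is a polynomial-time $(1+\eps)$-approximation for npSMC-G on interval graphs.
\end{theorem}

Some restriction on the groups is needed. With arbitrarily many groups, a ratio of $2-\eps$ is ruled out already on a clique, under a variant of the unique games conjecture~\cite{BK09}; see~\cite{LLM25}. For arbitrarily many groups we do not improve the ratio of~\cite{LLM25}. Their framework needs a guarantee relative to the heaviest clique, whereas ours is relative to $\opt$.

\subsection{Details on Related Problems and Prior Work}

\paragraph{Dynamic Storage Allocation.}
Kierstead gave the first constant ratio, $80$, and then the ratio $6$~\cite{Kie88,Kie91}. Gergov improved this to $5$ and to $3$~\cite{Ger96,Ger99}. The work closest to ours is that of Buchsbaum et al.~\cite{BKKRT04}, who obtained $2+\eps$ as well as approximation schemes for special cases. We are not aware of a later improvement. The idea of packing small jobs into larger ones and the dynamic program for large jobs both appear in their paper. Their packing approximately preserves the weight of the heaviest clique, while we need to preserve the optimum in the presence of large jobs. We use their theorem on small jobs as a black box.

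\paragraph{Storage Allocation with Profits.}
In this variant, one selects a most profitable subset of jobs that fits below given capacities. M\"omke and Wiese gave a $(2+\eps)$-approximation~\cite{MW15}. They later broke the factor $2$ for uniform capacities and gave a quasi-polynomial scheme with resource augmentation~\cite{MW20}. They also organize small jobs into boxes. In that setting, one may discard any set of jobs of small total profit. Here, the jobs that we set aside must be light at every single position.

\paragraph{Sum Multicoloring and Groups.}
Gandhi et al.~\cite{GHKS08} gave an $11.273$-approximation for non-preemptive sum multicoloring of interval graphs, and Lindermayr, Liu, and Megow~\cite{LLM25} studied the extension to groups. For unit jobs on line graphs, Rohwedder and Schnaars~\cite{RS26} recently obtained an asymptotic $(2+\eps)$-approximation for group completion times.

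\paragraph{Standard Techniques.}
We round spans to quantiles in the spirit of linear grouping~\cite{FL81}. We also discard one of many disjoint layers, as in the shifting technique~\cite{HM85}.

\section{Boxing the Small Jobs at Few Positions}\label{sec:boxing}

We begin with notation. A job \emph{contains}, \emph{meets}, or \emph{lies in} a set of positions if its span does. For a job set $X$, let $p(X)$ be its total size. The \emph{load} of $X$ at a position is the total size of its jobs containing that position, and $\load(X)$ is the maximum over all positions. Every schedule for $X$ has makespan at least $\load(X)$. The \emph{hull} of a set of positions or of jobs is the smallest interval containing these positions or spans.

\begin{theorem}[Buchsbaum et al.~\cite{BKKRT04}]\label{thm:bkkrt}
There is a deterministic polynomial-time algorithm that schedules any job set of load $L$ and largest size $p_{\max}$ with makespan at most $\big(1+O((p_{\max}/L)^{1/7})\big)L$.
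\end{theorem}

The error term is $O(p_{\max}^{1/7}L^{6/7})$, and $p_{\max}\le L$. This gives two consequences.
\begin{enumerate}[label=(B\arabic*),nosep]
\item\label{B1} There is an absolute integer constant $c_0\ge1$ such that the makespan is at most $c_0L$.
\item\label{B2} For every $w\in(0,1)$ there is a computable $\kappa\in(0,w]$ such that, for every $\Lambda$, the makespan is at most $(1+w)\Lambda$ whenever $L\le\Lambda$ and $p_{\max}\le\kappa\Lambda$.
\end{enumerate}
In this section and the next, we fix an integer $N\ge100c_0$, set $w:=1/N$, and take $\kappa$ from~\ref{B2}. All constants may depend on $N$. They are computable and can be chosen rational.

A \emph{grid} is a finite set of positions. Splitting the integer line immediately before each grid point yields the \emph{cells} of the grid. A job that contains no grid point lies in a single cell. A job \emph{cuts} a cell if it meets the cell but does not contain it. A grid is \emph{$(h,C)$-sparse} for an instance if every job of size at most $h$ contains at most $C$ grid points.

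\begin{lemma}\label{lem:refine}
Let $X$ be a job set and $\theta>0$. We can compute a grid of at most $2p(X)/\theta+2$ points such that the jobs of $X$ that cut any given cell have total size at most $\theta$. If $X\neq\emptyset$, its first point is the first position of the hull of $X$, and its last point is the position following that hull.
\end{lemma}
\begin{proof}
For $X=\emptyset$, take the empty grid. Otherwise, for each $j\in X$, put weight $p_j$ on the first position of $I_j$ and on the position following $I_j$. A job that cuts a cell puts weight on a position of that cell other than its first one. Take the two prescribed points and sweep from left to right. Add the current position whenever the weight seen after the previous grid point exceeds $\theta$. This happens at most $2p(X)/\theta$ times.
\end{proof}

We call this grid the \emph{$\theta$-grid} of $X$. The bound on cutting jobs remains true if we add further points.

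In a given schedule, the \emph{core} of job $j$ is the rectangle $I_j\times[y_j+wp_j,\;y_j+(1-w)p_j)$. A \emph{box} of height $H$ is the product of an interval of positions and a half-open time interval of length $H$ within $[0,1)$. The following lemma is our main structural tool.

\begin{lemma}\label{lem:boxing}
For all $h>0$ and all integers $C,n_0\ge1$, there is $\delta\in(0,wh]$ with the following property. Consider a schedule of makespan at most $1$, an $(h,C)$-sparse grid $G$, and a non-empty set $T_0\subseteq G$ of at most $n_0$ points. Then there are $H\in[\delta,w]$, a job set $D$, and pairwise disjoint boxes of height $H$ such that:
\begin{enumerate}[label=(\roman*),nosep]
\item $\load(D)\le15w$.
\item Every job outside $D$ either has size at most $\kappa H$ and lies inside a box, or has a core that is disjoint from all boxes.
\item Every job of size at most $\kappa\delta$ that contains a point of $T_0$ belongs to $D$ or lies inside a box.
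\item The positions used by $D$ and by the boxes lie in an interval that extends the hull of $T_0$ by at most $(N+2)(C+1)$ points of $G$ on either side.
\end{enumerate}
\end{lemma}

The difficulty is that boxing the jobs through $T_0$ disturbs the jobs next to their ends, boxing those disturbs further jobs, and so on. We follow this process for $N$ generations. We then divide time into thin bands and stop the process at a random generation in each band.

\begin{proof}
Call a job \emph{minor} if its size is at most $h$.

\medskip\noindent\emph{Generations.}
For $s=0,\dots,N$, let $J_s$ be the set of minor jobs that contain a point of $T_s$. Let $T_{s+1}$ be the union of $T_s$ and the $(w^4/n_s)$-grid of $J_s$, and let $n_{s+1}:=n_s+2n_s^2/w^4+2$. Since the load is at most $1$, induction gives $p(J_s)\le|T_s|\le n_s$. We have $J_0\subseteq\dots\subseteq J_N$, and
\begin{equation}\label{eq:cut}
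\text{the jobs of $J_s$ that cut any given cell of $T_{s+1}$ have total size at most $w^4/n_s$.}
\end{equation}
Let $E$ be the hull of $T_{N+1}$. All jobs of $J_N$ lie in $E$.

\medskip\noindent\emph{The height $H$.}
For $1\le s\le N$ and a cell $Q$ of $T_s$, let $X_{s,Q}\subseteq[0,1)$ be the set of times at which some job of $J_{s-1}$ containing $Q$ is running. The maximal intervals of $[0,1)\setminus X_{s,Q}$ are the \emph{gaps} of $(s,Q)$. List the sizes of all jobs in $J_N$ and the lengths of the gaps of all pairs $(s,Q)$. The listed numbers sum to at most $W:=n_N+\sum_{s=1}^N(n_s+1)$.

Fix $NW$ candidate values $H$, independently of the schedule, such that the ranges $(\kappa H,H/w^3]$ are pairwise disjoint and each candidate satisfies
\[
1/H\in\mathbb N,\qquad H\le wh,\qquad H<w^2/(n_{N+1}+1).
\]
Let $\delta$ be the smallest candidate. By averaging, we can choose a candidate $H$ such that
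\begin{equation}\label{eq:scale}
\text{the listed numbers in $(\kappa H,H/w^3]$ sum to at most $w$.}
\end{equation}
A job is \emph{thin} if $p_j\le\kappa H$, \emph{tall} if $p_j>H/w$, and \emph{medium} otherwise. Thin and medium jobs are minor. Divide $[0,1)$ into $1/H$ \emph{bands} of length $H$. A thin job \emph{belongs} to a band if it runs entirely within that band. We define $D$ as the union of five sets.

\medskip\noindent\emph{Stopping the generations.}
Let $D_1$ consist of the thin jobs that meet $E$ and belong to no band. At any position, at most one job crosses each band boundary, so $\load(D_1)\le\kappa\le w$. Let $D_2$ consist of the medium jobs in $J_N$. By~\eqref{eq:scale}, $\load(D_2)\le w$.

For every band $b$, choose $s(b)\in\{1,\dots,N\}$ independently and uniformly at random. Let $D_3$ consist, over all $b$, of the thin jobs of band $b$ in $J_{s(b)}\setminus J_{s(b)-1}$. Fix a cell $Q$ of $T_{N+1}$. The total size of the jobs of $D_3$ containing $Q$ is a sum of $1/H$ independent terms, one for each band. Each term lies in $[0,H]$ and has mean at most $H/N$, because the sets $J_s\setminus J_{s-1}$ are disjoint. Hence the sum has mean at most $w$ and variance at most $H$. By Chebyshev's inequality, it exceeds $2w$ with probability at most $H/w^2$. There are at most $n_{N+1}+1$ cells, so we can fix an outcome in which no sum exceeds $2w$. Together with~\eqref{eq:cut} for $s=N$, this gives $\load(D_3)\le3w$.

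\medskip\noindent\emph{Active cells.}
Consider a band $b$ and write $s=s(b)$. The thin jobs of band $b$ in $J_{s-1}$ are its \emph{old} jobs. A cell of $T_s$ is \emph{active} for $b$ if the old jobs meeting it have total size at least $wH/n_{s-1}$. An active cell meets the hull of $J_{s-1}$. By the construction of $T_s$, it therefore lies in that hull, and hence in $E$.

Let $D_4$ consist of the old jobs that meet a cell that is inactive for their band. Fix $b$ and $x\in T_{s-1}$. Any such job of band $b$ that contains $x$ meets the nearest inactive cell to the left or to the right of $x$, where we count the cell of $x$ as lying to the right. These jobs thus have total size at most $2wH/n_{s-1}$. Summing over $x$ and $b$ gives $p(D_4)\le2w$.

A thin job of band $b$ outside $D_3\cup D_4$ is either old and meets only active cells, or contains no point of $T_s$ and lies in one cell. Therefore,
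\begin{equation}\label{eq:separate}
\text{such a job meets only active cells or only inactive cells.}
\end{equation}

\medskip\noindent\emph{Medium jobs.}
Let $D_5$ consist of the medium jobs outside $J_N$ whose rectangle intersects $Q\times b$ for some band $b$ and some cell $Q$ that is active for $b$. Such a job contains no point of $T_N$, so it lies in $Q$. We bound the load of $D_5$ at a position $x$. For each of the $N$ values of $s=s(b)$, only the cell $Q$ of $T_s$ containing $x$ is relevant. There are two cases.

Suppose first that some old job of $b$ contains $Q$. Then $X_{s,Q}$ intersects $b$. The medium job runs inside a gap of $(s,Q)$ of length more than $\kappa H$, and it comes within distance $H$ of an end of this gap. By~\eqref{eq:scale}, gaps of length at most $H/w^3$ account for load at most $w$ in total. Each pair $(s,Q)$ has at most $w^3/H$ longer gaps. In each of them, the jobs in question run within distance $H+H/w\le2H/w$ of one of the two ends. So the longer gaps account for load at most $N\cdot(w^3/H)\cdot(4H/w)=4w$.

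Suppose now that no old job of $b$ contains $Q$. Since $Q$ is active, the old jobs of $b$ that cut $Q$ have total size at least $wH/n_{s-1}$. By~\eqref{eq:cut}, there are at most $w^3/H$ such bands for each $s$. The medium jobs that intersect one band run within a time interval of length $H+2H/w\le3H/w$. So this case accounts for load at most $N\cdot(w^3/H)\cdot(3H/w)=3w$.

Thus $\load(D_5)\le8w$, and $D:=D_1\cup\dots\cup D_5$ satisfies (i).

\medskip\noindent\emph{The boxes.}
For each band $b$, take its thin jobs outside $D$ that meet an active cell. Split the union of their spans into maximal intervals $I$, and create the box $I\times b$ for each of them. The boxes are disjoint and contain these jobs. In particular, they contain all old jobs outside $D$, which gives (iii).

By~\eqref{eq:separate}, the boxes of band $b$ use only positions in active cells, and every other thin job outside $D$ is disjoint from them. Medium jobs outside $D$ are disjoint from the boxes by the definitions of $D_2$ and $D_5$. Suppose that the core of a tall job $j$ intersects a box of band $b$ at position $x$. Since $wp_j>H$, job $j$ runs throughout $b$. But some thin job of band $b$ also contains $x$, a contradiction. This proves (ii).

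Finally, since $G$ is sparse, the hull of $T_{s+1}$ extends that of $T_s$ by at most $C+1$ points of $G$ on either side. The boxes use only positions in $E$, and every job of $D$ is minor and meets $E$. This proves (iv).
\end{proof}

\section{Replacing Small Jobs by Slabs}\label{sec:slabs}

The boxes of Lemma~\ref{lem:boxing} depend on a schedule that we do not know. We now derive a modification of the instance that does not refer to them.

Given a grid $G$, a \emph{bundle} is a non-empty set $A$ of jobs with a common tail, together with an interval $I_A$ and a \emph{pivot} in $G$. Every job of $A$ lies in $I_A$ and contains the pivot. To \emph{replace $A$ by slabs of size $\sigma$}, we delete its jobs and add $\lceil(1+w)p(A)/\sigma\rceil$ new jobs, each with span $I_A$, size $\sigma$, and the tail of $A$.

\begin{lemma}\label{lem:slabs}
For all $h\in(0,1]$ and all integers $C\ge1$ there is $\theta>0$, and for every further integer $M\ge1$ there is $\sigma\in(0,wh]$, with the following property. Consider an instance with optimum at most $1/2$, an $(h,C)$-sparse grid $G$, and a family of disjoint bundles such that:
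\begin{enumerate}[label=(\alph*),nosep]
\item Every bundled job has size at most $\sigma$, and every $I_A$ contains at most $C$ points of $G$.
\item Every position lies in $I_A$ for at most $M$ bundles $A$.
\item For every position $x$, the jobs $j\in A$ with $x\in I_A\setminus I_j$ have total size at most $\theta$, summed over all bundles $A$.
\end{enumerate}
Then replacing all bundles by slabs of size $\sigma$ increases the optimum by at most $50c_0w$.
\end{lemma}

\begin{proof}
Let $n_0:=2(N+2)(C+1)+1$, take $\delta$ from Lemma~\ref{lem:boxing}, and set
\[
\theta:=\frac{w\delta}{4C},\qquad \sigma:=\min\Big\{\kappa\delta,\ \frac{w\delta}{2M}\Big\}.
\]
Divide $G$ from left to right into blocks of $n_0$ points, where the last block may be smaller. In a first round, we replace the bundles with pivots in even blocks. In a second round, we replace the others. We show that one round turns a schedule of value at most $1$ into a schedule whose value is larger by at most $25c_0w\le1/4$. By (a), the grid is still sparse after the first round, so this proves the lemma.

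Apply Lemma~\ref{lem:boxing} to the current schedule once for each block of the round, with that block as $T_0$. By (iv) and the choice of $n_0$, different applications use disjoint intervals of positions. Hence the union $D$ of their sets has load at most $15w$, and every position is used by at most $1/\delta$ boxes. By (iii), every job in a bundle of this round is in $D$ or inside a box.

\medskip\noindent\emph{Extending the spans.}
Extend the span of each such job $j\in A$ to $I_A$. By (c), this adds at most $\theta$ to the load of $D$ and to the load in each box. If an extended job no longer fits into its box, move it to $D$. Its extension then contains the position just before or just after the box. By (c), the jobs moved out of one box therefore have total size at most $2\theta$.

If a moved job contains position $x$, then by (a) its pivot is one of $2C$ grid points around $x$. Its former box uses this pivot. So at most $2C/\delta$ boxes contribute at $x$, and the moved jobs have load at most $4C\theta/\delta=w$. Now $\load(D)\le17w$.

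\medskip\noindent\emph{Distributing the slabs.}
If the jobs of bundle $A$ that remain in a box have total size $a$, replace them by $\lfloor a/\sigma\rfloor$ slabs of $A$. In $D$, replace the jobs of $A$ by all remaining slabs of $A$. At most $1/\delta$ boxes use the pivot of $A$, so these remaining slabs have total size at most
\[
p(A\cap D)+w\,p(A)+(1/\delta+1)\sigma .
\]
At any position $x$, the bundles with $x\in I_A$ have total size at most $1+\theta\le2$, and there are at most $M$ of them. Thus
\[
\load(D)\le17w+2w+M(1/\delta+1)\sigma\le20w .
\]
The contents of a box of height $H$ now have load at most $H+\theta\le(1+w)H$ and sizes at most $\kappa H$. By~\ref{B2}, they can be scheduled with makespan at most $(1+w)^2H\le H/(1-2w)$.

\medskip\noindent\emph{The new schedule.}
Take the boxes and the cores of all jobs that are neither in a box nor in $D$. They are pairwise disjoint by (ii). Multiply all times by $1/(1-2w)$, which moves each time in $[0,1]$ by at most $4w$. Each core now has the size of its job, and each box can hold its contents. Every job or slab in a box has the same tail as some job that was originally in that box, and $H\le w$. So the value grows by at most $5w$.

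Finally, schedule $D$ first, with makespan at most $20c_0w$ by~\ref{B1}, and delay everything else by that amount. All tails in $D$ are at most the old value. The total increase is at most $5w+20c_0w\le25c_0w$.
\end{proof}

\section{The Approximation Scheme}\label{sec:scheme}

We now prove Theorem~\ref{thm:main}. Assume that $1/\eps$ is an integer and at least $100$. Set
\[
c:=\eps^2,\qquad K:=1/c,\qquad N:=100c_0K^2,\qquad w:=1/N,\qquad C:=5N,
\]
and let $R_i:=5c-4iw$ for $0\le i\le K$. Note that $4c\le R_i\le5c$.

Scale the input so that $c_0$ times its load plus its largest tail equals $1/4$. By~\ref{B1},
\begin{equation}\label{eq:normalize}
\frac{1}{4(c_0+1)}\le\opt\le\frac14 .
\end{equation}
Round all tails up to multiples of $\eps$. This increases the optimum by at most $\eps$ and leaves at most $1/\eps$ distinct tails. We keep writing $\opt$ for the optimum before rounding.

The next lemma selects the long jobs that we move into the reserve in one stage.

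\begin{lemma}\label{lem:batch}
Let $X$ be a set of input jobs of size at most $c/3$. We can compute a batch $B\subseteq X$ and a grid $G'\subseteq\{1,\dots,2n+1\}$ such that:
\begin{enumerate}[label=(\roman*),nosep]
\item At every position, the load of $B$ is at least $c$ or equals the load of $X$.
\item $\load(B)\le4c$.
\item Every job of $X\setminus B$ contains at most $C$ points of $G'$.
\item The jobs of $B$ that cut any given cell of $G'$ have total size at most $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $x_1:=1$, and repeat the following until $x_k=2n+1$. If the load of $X$ at $x_k$ is less than $c$, select all jobs containing $x_k$ and set $x_{k+1}:=x_k+1$. Otherwise, select jobs containing $x_k$ in non-increasing order of their last positions until their total size is at least $c$. In this case, let $x_{k+1}$ be the first position after $x_k$ that some job selected in this step does not contain. A job may be selected in several steps. Let $B$ be the set of all selected jobs. Property (i) holds by construction.

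A job that contains both $x_k$ and $x_{k+1}$ is selected at $x_k$. Hence a job of $B$ that meets $Q_k:=\{x_k,\dots,x_{k+1}-1\}$ is selected at $x_{k-1}$, $x_k$, or $x_{k+1}$. These jobs have total size at most $3(c+c/3)=4c$, which gives (ii).

Let $G'$ consist of all points $x_k$ and, for each $k$, the points in $Q_k$ of the $w$-grid of the jobs of $B$ meeting $Q_k$. This gives (iv) and adds at most $2N+2$ points to each $Q_k$. A job outside $B$ contains at most one point $x_k$, so it meets at most two intervals $Q_k$. It thus contains at most $4N+5\le C$ points of $G'$.
\end{proof}

\paragraph{Invariants.}
The algorithm creates slabs and \emph{stores} input jobs and other slabs inside them. A stored item has the same tail as its slab, lies in the span of the slab, and has a fixed time offset within it. Items stored in the same slab do not overlap. A schedule for all items that are not stored therefore induces a schedule for all input jobs, and its value is no larger.

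After stage $i$, let $\cJ_i$ be the instance formed by all items that are not stored. We also maintain a grid $G_i$ with $\{0,2n+1\}\subseteq G_i\subseteq\{0,\dots,2n+1\}$ and a number $\sigma_i>0$ that depends only on $\eps$ and $i$. Every slab has size at least $\sigma_i$. Set
\[
h_i:=\tfrac12\kappa\min\{c,\sigma_i\},
\]
and call the jobs of $\cJ_i$ of size at most $h_i$ \emph{loose}. All loose jobs are input jobs. The invariants are as follows.
\begin{enumerate}[label=(I\arabic*),nosep]
\item\label{I1} The loose jobs contain no point of $G_i$ and have load at most $1-ic$.
\item\label{I2} For every bounded cell $Q$ of $G_i$ and every tail $q$, there is a \emph{reserve}. It consists of empty slabs with span $Q$, size $\sigma_i$, and tail $q$, of total size at least $R_i$. These slabs may themselves be stored.
\item\label{I3} The optimum of $\cJ_i$ is at most $\opt+6\eps+50c_0wi$.
\end{enumerate}
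Since $50c_0wK\le\eps$, the bound in~\ref{I3} is always at most $\opt+7\eps\le1/2$.

Initially, let $G_0:=\{0,2n+1\}$ and $\sigma_0:=5c$. For each tail, add one slab with this tail, span $\{0,\dots,2n\}$, and size $\sigma_0$. Scheduling these slabs first costs at most $5c/\eps=5\eps$. So the invariants hold for $i=0$.

\paragraph{One stage.}
Suppose that the invariants hold for some $i<K$. Take $\theta$ from Lemma~\ref{lem:slabs} for $h=h_i$ and $C$. Let $\sigma_{i+1}$ be the size that this lemma provides for
\[
M:=\big\lceil\eps^{-1}\big(2C(4C/\theta+2)^2+1\big)\big\rceil .
\]
Then $\sigma_{i+1}\le wh_i$. The next stage has four steps.
\begin{enumerate}[label=(\arabic*)]
\item \textbf{Select a batch.} Apply Lemma~\ref{lem:batch} to the loose jobs to obtain $B$ and $G'$, and set $G_{i+1}:=G_i\cup G'$. For a bounded cell $Q'$ of $G_{i+1}$ and a tail $q$, let $\beta(Q',q)\le4c$ be the total size of the jobs of $B$ that have tail $q$ and contain $Q'$.

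\item \textbf{Use the reserve.} For each pair $(Q',q)$, create $\lceil(R_{i+1}-\beta(Q',q))/\sigma_{i+1}\rceil$ empty slabs with span $Q'$, size $\sigma_{i+1}$, and tail $q$. We call them \emph{fillers}. Store $B$ and the fillers in the current reserves.

\item \textbf{Restore the reserve.} For each pair $(Q',q)$, add $\lceil(1+w)\beta(Q',q)/\sigma_{i+1}\rceil$ empty slabs with span $Q'$, size $\sigma_{i+1}$, and tail $q$ to the instance. Together with the fillers for $(Q',q)$, they form the new reserve.

\item \textbf{Bundle the jobs at grid points.} For $x\in G_{i+1}$, let $Y_x$ be the set of loose jobs outside $B$ that have size at most $h_{i+1}$ and whose first point of $G_{i+1}$ is $x$. Define the \emph{rounded span} of $j\in Y_x$ as the union of the cells that $j$ meets in the $\frac{\theta}{2C}$-grid of $Y_x$. Jobs of $Y_x$ with equal tails and equal rounded spans form a bundle $A$ with pivot $x$, where $I_A$ is the rounded span. Replace each bundle by slabs of size $\sigma_{i+1}$, and store its jobs in these slabs.
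\end{enumerate}

\begin{lemma}\label{lem:store}
The items in steps (2) and (4) can be stored as required.
\end{lemma}
\begin{proof}
By~\ref{I1}, every job of $B$ lies in a bounded cell of $G_i$, and so does every filler. Fix such a cell $Q$ and a tail $q$, and consider the corresponding jobs and fillers. By Lemma~\ref{lem:batch}(iv), their load is at most $R_{i+1}+w+\sigma_{i+1}\le R_{i+1}+2w$. Their sizes are at most $h_i\le\kappa c$. By~\ref{B2}, we can schedule them with makespan at most
\[
(1+w)(R_{i+1}+2w)\le R_{i+1}+3w=R_i-w .
\]
Divide this schedule into time windows of length $\sigma_i-h_i$. The items that start in one window fit into one slab of size $\sigma_i$. If the reserve has $r$ slabs, then $r(\sigma_i-h_i)\ge(1-w)r\sigma_i\ge R_i-w$. So there are enough slabs.

In step (4), we stack the jobs of a bundle $A$ and open a new slab whenever the next job does not fit. Every slab except the last receives total size more than $\sigma_{i+1}-h_{i+1}\ge\sigma_{i+1}/(1+w)$. Hence $\lceil(1+w)p(A)/\sigma_{i+1}\rceil$ slabs suffice.
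\end{proof}

\begin{lemma}\label{lem:invariants}
The invariants hold after stage $i+1$.
\end{lemma}
\begin{proof}
A job that is loose after the stage was loose before it, is not in $B$, and is in no set $Y_x$. So it contains no point of $G_{i+1}$, and the load bound in~\ref{I1} follows from Lemma~\ref{lem:batch}(i). Invariant~\ref{I2} follows from steps (2) and (3).

For~\ref{I3}, we define an auxiliary instance $\cJ'$. Start from $\cJ_i$ and delete $B$. For each $j\in B$ and each cell $Q'\subseteq I_j$ of $G_{i+1}$, add \emph{placeholder} jobs with span $Q'$ and tail $q_j$. Their sizes are at most $\sigma_{i+1}$ and sum to $p_j$. In any schedule for $\cJ_i$, the placeholders of $j$ fit into the rectangle of $j$. Thus the optimum of $\cJ'$ is at most that of $\cJ_i$.

The placeholders with span $Q'$ and tail $q$ have total size $\beta(Q',q)$. If there are any, make them a bundle with interval $Q'$, whose pivot is the first position of $Q'$. Replacing these bundles and those of step (4) by slabs of size $\sigma_{i+1}$ turns $\cJ'$ into exactly $\cJ_{i+1}$. It remains to verify the conditions of Lemma~\ref{lem:slabs}.

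Every job of $\cJ'$ of size at most $h_i$ is a placeholder or a loose job outside $B$. A placeholder contains exactly one point of $G_{i+1}$. A loose job outside $B$ contains at most $C$, by~\ref{I1} and Lemma~\ref{lem:batch}(iii). So $G_{i+1}$ is $(h_i,C)$-sparse for $\cJ'$.

All jobs of $Y_x$ have $x$ as their first grid point. Hence the hull of $Y_x$ contains at most $C$ grid points, and it contains all rounded spans of $Y_x$. This gives (a). It also shows that every position lies in the hulls of at most $2C$ sets $Y_x$.

Since $p(Y_x)\le1$, the $\frac{\theta}{2C}$-grid of $Y_x$ has at most $4C/\theta+2$ points. So $Y_x$ has at most $(4C/\theta+2)^2$ rounded spans. Counting the tails and the placeholder bundles gives (b).

Finally, if a position lies in the rounded span of $j\in Y_x$ but not in $I_j$, then $j$ cuts the cell of this position in the $\frac{\theta}{2C}$-grid of $Y_x$. Such jobs have total size at most $2C\cdot\theta/(2C)=\theta$. Placeholders contribute nothing, so (c) holds. Lemma~\ref{lem:slabs} now gives~\ref{I3}.
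\end{proof}

After $K$ stages, only large jobs remain, and we finish by dynamic programming.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\ref{I1}, every job of $\cJ_K$ has size more than $h_K$. By~\ref{I3}, the optimum of $\cJ_K$ is at most $\opt+7\eps\le1/2$. Hence every position is contained in at most $1/h_K$ jobs.

Round all sizes up to multiples of $u:=\eps h_K$. Multiplying the start times of an optimal schedule by $1+\eps$ shows that the optimum is now at most $\opt+8\eps\le1$. As all sizes are multiples of $u$, we can round the start times down to multiples of $u$ and keep the schedule feasible.

A \emph{state} at position $x$ assigns start times in $\{0,u,2u,\dots\}\cap[0,1]$ to the jobs containing $x$ so that they do not overlap. There are at most $(1+1/u)^{1/h_K}$ states per position. Schedules with such start times correspond to sequences of states in which consecutive states agree on their common jobs. A left-to-right dynamic program finds a sequence of minimum value. Unpacking the slabs then gives a schedule for the input whose value, by~\eqref{eq:normalize}, is at most
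\[
\opt+8\eps\le\big(1+32(c_0+1)\eps\big)\opt .
\]
Rescaling $\eps$ gives the claimed ratio.

Lemmas~\ref{lem:boxing} and~\ref{lem:slabs} enter the algorithm only through their constants, which are computable from $\eps$. Each stage creates at most $n$ times a function of $\eps$ many slabs and makes polynomially many calls to the algorithm of Theorem~\ref{thm:bkkrt}. This gives the claimed running time.
\end{proof}

\subsection{Application to Group Completion Times}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Let $g$ be the number of groups, all of which we may assume to be non-empty, and let $\eps\le1/2$. Jobs in no group are appended at the end. There is an optimal schedule whose group completion times $C_S^*$ lie between $\min_jp_j$ and $\sum_jp_j$. We guess powers $d_S$ of $1+\eps$ with $C_S^*\le d_S\le(1+\eps)C_S^*$. For fixed $g$, there are polynomially many guesses, and we return the best schedule found.

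Give job $j$ the deadline $d_j:=\min_{S\ni j}d_S$. Sort the distinct deadlines, and start a new cluster whenever a deadline exceeds $1/\eps$ times its predecessor. Consider the jobs of a cluster with largest deadline $\Delta$. They satisfy $d_j\ge\eps^{g-1}\Delta$. With tails $q_j:=\Delta-d_j$, they have a schedule of value at most $\Delta$. Theorem~\ref{thm:main} with accuracy $\eps^g$ therefore schedules them so that
\[
C_j\le d_j+\eps^g\Delta\le(1+\eps)d_j .
\]
Concatenate these schedules in increasing order of deadlines. Earlier clusters delay job $j$ by at most $(1+\eps)(\eps+\eps^2+\cdots)d_j\le3\eps d_j$. Thus every group $S$ completes by time $(1+4\eps)(1+\eps)C_S^*$, and rescaling $\eps$ finishes the proof.
\end{proof}

\section{Conclusion}

Dynamic storage allocation can be approximated arbitrarily well, also with delivery times or a fixed number of weighted groups. The reason is structural: every instance can be packed, in polynomial time and at a small loss, into one in which each position is contained in a bounded number of jobs. Three questions remain. The first is whether the dependence on $\eps$ can be made moderate. The second is whether npSMC-G on interval graphs with arbitrarily many groups admits a $(2+\eps)$-approximation, which would match the preemptive guarantee of~\cite{LLM25}. The third is the worst-case ratio between the optimal makespan and the load, which our algorithm bypasses but does not determine.

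\end{document}
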